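# The monodromy of the trigonometric Casimir connection, in all types and for all values of the parameter

Claude

*Autonomous unpublished manuscript*

**Abstract.** Toledano Laredo conjectured that the monodromy of the trigonometric Casimir connection of a simple Lie algebra $\mathfrak g$ is given by the quantum Weyl group operators of the quantum loop algebra. We prove this for every $\mathfrak g$, every finite-dimensional Yangian module and every value of the parameter, formal or complex. At roots of unity, the flat sections form a module over Lusztig's divided-power form. The method comes from Tarasov's work on the level-zero qKZ equation.

## 1. Introduction

### 1.1. The problem

Let $\mathfrak g$ be a complex simple Lie algebra, with simply connected group $G$, Cartan subalgebra $\mathfrak h$, simple roots $\alpha_i$ $(i\in I)$ and highest root $\theta$. Put $d_i=(\alpha_i,\alpha_i)/2$, equal to $1$ for short roots, and $\mathrm i=\sqrt{-1}$.

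Let $Y_\hbar$ be the Yangian, with generators $\xi_{i,r},x^\pm_{i,r}$ as in [GTL2], and let $Y=Y_1$. A $Y$-module $V$ becomes a $Y_\hbar$-module when the generators of level $r$ are multiplied by $\hbar^r$. For $\hbar\ne0$, all $Y_\hbar$-modules arise this way. Define a linear map $T:\mathfrak h\to Y$ by $T(\xi_{i,0})=\xi_{i,1}-\frac12\xi_{i,0}^2$. Then
$$[T(h),x^\pm_{i,r}]=\pm\alpha_i(h)\,x^\pm_{i,r+1}.\tag{1}$$

The trigonometric Casimir connection, pulled back to $\mathfrak h$, is
$$\nabla=d-\hbar\omega,\qquad \omega=-T(dx)+\frac12\sum_{\alpha>0}\frac{d\alpha}{e^\alpha-1}\,\kappa_\alpha,\qquad \kappa_\alpha=\tfrac{(\alpha,\alpha)}2(e_\alpha f_\alpha+f_\alpha e_\alpha).$$
It is flat and Weyl group equivariant [TL1]. Our $\hbar$ is twice the parameter used there.

Put $\delta=-2\pi\mathrm i$ and regard the affine roots $\alpha+k\delta$ as functions on $\mathfrak h$. Let $\alpha_0=\delta-\theta$ and $\hat I=I\cup\{0\}$. Let $\mathrm{Sol}_\hbar(V)$ be the space of $V$-valued flat sections on the convex domain
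$$\mathcal D=\{x\in\mathfrak h:\ \operatorname{Im}\alpha_i(x)<0\ \text{ for all } i\in\hat I\}.$$
It is graded by $\mathfrak h$-weights. Evaluation at a point identifies it with $V$. Parallel transport is entire in $\hbar$, so holomorphy in $\hbar$ does not depend on the point chosen.

Let $(e_i,h_i,f_i)$, $i\in I$, be the Chevalley triples, and choose a triple $(e_0,h_0,f_0)$ for the root $-\theta$. Put $\tilde s_i=\exp(e_i)\exp(-f_i)\exp(e_i)$. The monodromy action of the affine braid group is generated by
$$(S_i\psi)(x)=\tilde s_i\,\psi(s_ix),\qquad i\in\hat I,$$
where $\psi$ is continued from $\mathcal D$ to $s_i\mathcal D$ through $\operatorname{Re}\alpha_i>0$.

Let $q=e^{\pi\mathrm i\hbar}$ and $q_i=q^{d_i}$, with $d_0=(\theta,\theta)/2$. Let $U_q^{\rm res}(L\mathfrak g)$ be Lusztig's form of the quantum loop algebra, generated by $K_i^{\pm1}$ and the divided powers $E_i^{(r)},F_i^{(r)}$, $i\in\hat I$. On vectors of $h_i$-weight $n$, the quantum Weyl group operator is [L, §5.2]
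$$\mathbb T_i=\sum_{b-a-c=n}(-1)^bq_i^{\,b-ac}E_i^{(a)}F_i^{(b)}E_i^{(c)}.$$

Toledano Laredo [TL1] conjectured, for formal $\hbar$, that the monodromy is equivalent to the action of the $\mathbb T_i$ on finite-dimensional modules of the quantum loop algebra.

### 1.2. Previous results

Gautam and Toledano Laredo [GTL1] proved the conjecture for $\mathfrak{sl}_2$, formal $\hbar$ and tensor products of evaluation modules. They note that their method extends to such modules for $\mathfrak{sl}_n$. Cherednik [Ch] treated the affine KZ connection, which covers the zero weight spaces of small modules. The rational analogue of the conjecture is known for formal $\hbar$ [TL2, ATL]. Smirnov [S] and Zhu [Z1] proved analogues for Hilbert schemes and for quiver varieties of affine type $A$.

Two further results have been announced. One is by Bezrukavnikov and Okounkov for Nakajima varieties [O, §3.2]. The other is a proof for general $\mathfrak g$ by Gautam and Toledano Laredo, described as forthcoming in [EV]. I know of no written proof of either, and in June 2026 the general statement was still listed as a conjecture [Z2].

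### 1.3. New results

**Theorem A.** Let $V$ be any finite-dimensional $Y$-module and $\hbar$ any complex number. Then $\mathrm{Sol}_\hbar(V)$ carries an action of $U_q^{\rm res}(L\mathfrak g)$, natural in $V$, with $K_i=q_i^{h_i}$ and the following properties.

1. $S_i=\mathbb T_i$ for all $i\in\hat I$.
2. All $E_i^{(r)}$ and $F_i^{(r)}$ are entire functions of $\hbar$.
3. For small irrational $\hbar$, the action is the Gautam–Toledano Laredo action (3) below, up to rescaling the Chevalley generators.

**Corollary B.** The conjecture holds in its formal form. For every $Y_\hbar$-module that is free of finite rank over $\mathbb C[[\hbar]]$, the flat sections form a $U_\hbar(L\mathfrak g)$-module on which $S_i=\mathbb T_i$.

**Corollary C.** If $\hbar\notin\mathbb Q$, every simple finite-dimensional type 1 module of $U_q(L\mathfrak g)$ is of the form $\mathrm{Sol}_\hbar(V)$.

Theorem A is stronger than the conjecture. It allows resonant modules and roots of unity, where canonical solutions need not exist and the functor of [GTL2] need not be defined.

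### 1.4. Method

Tarasov [T] pairs rational functions with periodic ones by hypergeometric integrals. Using total differences, he shows that these integrals satisfy a differential equation in the twist $\mu$. He proves that they are complete for $\mu\neq0$ and then follows them to the singular point $\mu=0$. There he finds the operators $F$ and $F^{(2)}$ of $U_q(\mathfrak{sl}_2)$, at $q=\mathrm i$, acting on the periodic functions. Up to normalization, his equation is $\nabla$ for $\mathfrak{sl}_2$, $V=(\mathbb C^2)^{\otimes n}$ and $\hbar=1/2$.

In §3 we follow this strategy for variable $\hbar$, with the integrals of [TV1] (see also [TV2]). It gives a formula for the quantum group generators at the singular point that involves only $\mathfrak{sl}_2$. In §4 we pass to higher rank, by a reduction like Cherednik's. In §5 the same formula turns the absence of poles in $\hbar$ into an algebraic identity, which we check on generic tensor products.

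## 2. Preliminaries

"Small $\hbar$" means that $|\hbar|$ is below a bound depending on the finitely many weight spaces under consideration. Powers of complex numbers are principal values. Standard facts about Yangians are in [CP, Ch. 12].

### 2.1. Two fundamental solutions

Let $\hbar$ be small and put $z_i=e^{-\alpha_i}$. On the tube where $\operatorname{Re}\alpha_i>0$ for all $i\in I$, there is a unique fundamental solution
$$\Psi(x)=H(z)\,e^{-\hbar T(x)},\qquad H(0)=1,$$
with $H$ holomorphic in the unit polydisc. It identifies $V$ with $\mathrm{Sol}_\hbar(V)$.

Fix $i\in I$ and put $\kappa_i=\kappa_{\alpha_i}$. Write $x=y+\zeta h_i/2$, where $\alpha_i(y)=0$ and $\operatorname{Re}\alpha_j(y)>0$ for $j\in I\setminus\{i\}$. In the variable $\zeta$ the equation reads
$$\partial_\zeta\psi=\hbar\Big(\frac{\kappa_i}{2\zeta}+\sum_{l\ge1}B_l(y)\zeta^{l-1}\Big)\psi,\qquad B_l(y)\in Y.$$
Its Frobenius solution is $\Theta=H_y(\zeta)\,\zeta^{\hbar\kappa_i/2}$, where $H_y=\sum_k H_{y,k}\zeta^k$ and
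$$H_{y,0}=1,\qquad \big(k-\tfrac\hbar2\operatorname{ad}\kappa_i\big)H_{y,k}=\hbar\sum_{l=1}^kB_lH_{y,k-l}.\tag{2}$$

### 2.2. The Gautam–Toledano Laredo operators

Consider the $Y_\hbar$-fields $\xi_i(u)=1+\hbar\sum_r\xi_{i,r}u^{-r-1}$ and $x_i^\pm(u)=\hbar\sum_r x^\pm_{i,r}u^{-r-1}$. They act on $V$ as rational functions with poles of size $O(\hbar)$. For small $\hbar$ put
$$g_i^\pm(u)=\lim_{N\to\infty}N^{\mp\hbar\xi_{i,0}}\prod_{l=1}^N\xi_i(u\pm l),$$
$$\mathcal X^\pm_{i,k}=\frac{\sqrt{d_i}\,\Gamma(d_i\hbar)}{2\pi\mathrm i}\oint_{|u|=1/2}e^{2\pi\mathrm iku}\,x_i^\pm(u)\,g_i^\mp(u)\,du.\tag{3}$$

**Theorem [GTL2].** For small irrational $\hbar$, the operators $\mathcal X^\pm_{i,k}$ and $K_i=q_i^{h_i}$ are the Drinfeld generators of an action of $U_q(L\mathfrak g)$ on $V$.

In [GTL2] the integrand contains $g_i^\pm x_i^\pm$. Formula (3) is its transpose under the anti-involutions $x^+_{i,r}\leftrightarrow x^-_{i,r}$ and $\mathcal X^+_{i,k}\leftrightarrow\mathcal X^-_{i,k}$.

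The operators (3) are holomorphic at $\hbar=0$. Their Taylor coefficients are given by elements of $Y$ that do not depend on $V$.

### 2.3. A separation lemma

A *natural operator* is a family of linear endomorphisms of all $\mathfrak g$-locally finite $Y$-modules that commutes with module maps. Write $U(s)$ for the module $U$ with spectral parameter shifted by $s$.

**Lemma 1.** Let $U$ be a finite-dimensional $Y$-module on which $G$ acts faithfully. Suppose that for every $p$, a natural operator $N$ vanishes on $U(s_1)\otimes\dots\otimes U(s_p)$ for a Zariski dense set of $s\in\mathbb C^p$. Then $N=0$.

*Proof.* The operator $N$ vanishes on the polynomial modules $U^{\otimes p}[s]$. Every locally finite module is a quotient of a sum of modules $M=Y\otimes_{U\mathfrak g}L$, with $L$ a simple $G$-module. So it suffices to show that maps from $M$ to quotients of the polynomial modules separate points.

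Let $d=\dim U$, and let $\varpi$ span $\wedge^dU\subset U^{\otimes d}$. By faithfulness, $L$ embeds in some $U^{\otimes p}$. For each $\ell$, the $G$-map $v\mapsto\varpi^{\otimes\ell}\otimes v$ induces a $Y$-map
$$M\to U^{\otimes d\ell}[s]\otimes U^{\otimes p}.$$
Filter the source by level and the target by degree in $s$. Put $\mathfrak n=u\,\mathfrak g[u]$. By the PBW theorem, the associated graded map is
$$U(\mathfrak n)\otimes L\ni y\otimes v\mapsto y\varpi^{\otimes\ell}\otimes v,$$
where $Xu^r$ acts as $\sum_ks_k^rX^{(k)}$.

The map $\iota:\mathfrak n\to U^{\otimes d}[s]$, $Z\mapsto Z\varpi$, is injective, because $X^{(1)}\varpi\ne0$ for $X\ne0$. Let $y\neq0$ have PBW degree $\ell$. Take the part of $y\varpi^{\otimes\ell}$ that has positive degree in each of the $\ell$ groups of variables. It equals $\iota^{\otimes\ell}$ applied to the symmetrized symbol of $y$, so it is nonzero. Thus every nonzero element of $M$ survives for some $\ell$. ∎

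## 3. Rank one

Let $\mathfrak g=\mathfrak{sl}_2$. Use the root as the coordinate $x$, and put $\tau=\hbar T(h)/2$. The equation is
$$\psi'=\Big(-\tau+\frac{\hbar\kappa}{2(e^x-1)}\Big)\psi,\qquad \kappa=ef+fe,\tag{4}$$
with solutions $\Psi\sim e^{-x\tau}$ at $+\infty$ and $\Theta\sim x^{\hbar\kappa/2}$ at $0$. The connection matrix $C=\Theta^{-1}\Psi$ is a Drinfeld associator, so its Taylor series in $\hbar$ comes from $Y[[\hbar]]$.

Define
$$\gamma(r,s)=\frac{\Gamma(1+\hbar)\Gamma(1-\hbar)}{\Gamma(1-r\hbar)\Gamma(1+s\hbar)},\qquad\text{so that}\qquad\gamma(r,s)\gamma(s,r)=\frac{[r][s]}{rs}.$$
Similar factors occur in Xu's Stokes matrices [X]. For $v$ of weight $m$ with $ev=0$, put $X^+v=0$ and
$$X^-f^jv=\gamma(j+1,m-j)\,f^{j+1}v,\qquad X^+f^{j+1}v=\gamma(m-j,j+1)\,ef^{j+1}v.$$
The Taylor coefficients of $\gamma(r,s)$ are polynomials in $s-r$ and $rs$. For $(r,s)=(j+1,m-j)$, these two numbers are the eigenvalues of $h-1$ and $ef$ on $f^jv$. Hence $X^-\in U(\mathfrak{sl}_2)[[\hbar]]$.

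**Lemma 2.** On a finite-dimensional $\mathfrak{sl}_2$-module, $E=q^{1/2}X^+$, $F=q^{-1/2}X^-$ and $K=q^h$ define an action of $U_q(\mathfrak{sl}_2)$, and $\mathbb T=\tilde s\,q^{\kappa/2}$.

*Proof.* On $f^jv$ we have $[E,F]=[j+1][m-j]-[j][m-j+1]=[m-2j]$. Also
$$F^{(j)}v=q^{-j/2}c_j\frac{f^jv}{j!},\qquad c_j=\prod_{l=1}^j\frac{\Gamma(1+l\hbar)}{\Gamma(1+(m+1-l)\hbar)}=c_{m-j}.$$
By [L, 5.2.2], $\mathbb TF^{(j)}v=(-1)^{m-j}q^{(j+1)(m-j)}F^{(m-j)}v$. The claim follows because $\kappa/2$ acts on $f^jv$ by $(j+1)(m-j)-(m-2j)/2$. ∎

**Proposition 3.** On every finite-dimensional $Y$-module, $C\mathcal X_0^\pm C^{-1}=X^\pm$ for small $\hbar$.

The proof occupies the rest of this section. We use the classical identities
$$\sum_{\sigma\in S_k}\prod_{c<d}\frac{t_{\sigma c}-t_{\sigma d}+\eta}{t_{\sigma c}-t_{\sigma d}}=k!,\qquad\sum_{c=1}^k\prod_{d\ne c}\frac{t_c-t_d+\eta}{t_c-t_d}=k.\tag{5}$$
Put $\mathsf s(u)=\sin(\pi u)/\pi$. For a rational function $R=\prod(u-c)^{n_c}$, put
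$$R^\pm=\prod\Gamma\big(1\pm(u-c)\big)^{-n_c},\qquad\hat R=\prod\mathsf s(u-c)^{n_c}=R\,R^+R^-.$$

### 3.1. A model module

Fix real numbers $a_j^\circ<0<b_j^\circ$ $(1\le j\le n)$, with $a_i^\circ-a_j^\circ\notin\mathbb Z$ for $i\ne j$. Take $\hbar<0$ small, and put $a_j=\hbar a_j^\circ$ and $b_j=\hbar b_j^\circ$.

Let $P=\prod_j(u-a_j)$ and $Q=\prod_j(u-b_j)$. For $t=\{t_1,\dots,t_k\}$, let $\Sigma t=\sum_c t_c$ and
$$P_t(u)=P(u)\prod_c\frac{u-t_c+\hbar}{u-t_c},\qquad Q_t(u)=Q(u)\prod_c\frac{u-t_c-\hbar}{u-t_c}.$$

A *configuration* is a union of strings
$$A=\bigcup_j\{a_j,\ a_j-\hbar,\ \dots,\ a_j-(m_j-1)\hbar\},\qquad m_j\ge0.$$
Then $P_A=\prod_j(u-a_j+m_j\hbar)$, and its roots are the points that can be added to $A$. On finitely supported functions of configurations, let $\xi(u)$ act by $Q_A(u)/P_A(u)$, and let
$$(x_r^+w)(A)=\sum_{P_A(u)=0}\frac{u^r\,w(A\cup u)}{P_A'(u)},\qquad(x_r^-w)(A)=\frac1\hbar\sum_{u\in A}u^rQ_{A\setminus u}(u)\,w(A\setminus u).$$
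In the second sum, the coefficient vanishes unless $A\setminus u$ is a configuration.

These are the usual Gelfand–Tsetlin formulas, and they define a $Y_\hbar$-module. The diagonal part of $[x_r^+,x_s^-]=\xi_{r+s}$ is the residue theorem for $u^{r+s}Q_A/P_A$. The other relations follow from the factors by which $P_A$ and $Q_A$ change when a point is added.

After rescaling the weight spaces by powers of $\hbar$, this module comes from a single $Y$-module. Configurations of size $k$ have weight $\Lambda-2k$, where $\Lambda=\sum_j(a_j^\circ-b_j^\circ)<0$. The operator $\tau$ acts by $\tau_0-\Sigma A$, where $\tau_0=\sum_j(a_j^2-b_j^2)/4\hbar$. By (3), the matrix element of $\mathcal X_0^-$ from $A$ to $A\cup u$ is
$$\Gamma(\hbar)\,\frac{Q_AQ_A^+}{P_A^+}(u).\tag{6}$$

Let $\mathcal P_k$ be the space of symmetric polynomials in $k$ variables, of degree less than $n$ in each. Let $\mathcal W_k$ be the space of symmetric functions that are, in each variable $t_c$, combinations of $e^{\pi\mathrm ilt_c}$ with $l=1-n,3-n,\dots,n-1$.

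Evaluation identifies each of these spaces with the functions on configurations of size $k$. The dimensions agree, so it is enough to check injectivity. Suppose $w$ vanishes on all configurations. By induction on $k$, with $a_j$ replaced by $a_j-\hbar$, we get $w(a_j,\cdot)=0$ for each $j$. Interpolation gives $w=0$.

Define operators on symmetric polynomials that add one variable:
$$(\mathsf Pv)(t)=\sum_{u\in t}P_{t\setminus u}(u)\,v(t\setminus u),\qquad(\mathsf Qv)(t)=\sum_{u\in t}Q_{t\setminus u}(u)\,v(t\setminus u).$$
They commute, and $\mathsf Pv$ vanishes on configurations. On $\bigoplus_k\mathcal P_k$, Lagrange interpolation shows that $e$ extracts the coefficient of $t_k^{n-1}$. Moreover
$$f=\hbar^{-1}(\mathsf Q-\mathsf P),\qquad\tau=\tau_0-\Sigma t+\mathsf Pe.\tag{7}$$
Indeed, the terms of degree $n$ cancel on the right, and the values on configurations are correct.

All weights are negative, so the module is spanned by the vectors $f^rv$ with $ev=0$.

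### 3.2. The integrals satisfy the differential equation

Put
$$\Phi(t)=(-1)^{nk}\Delta(t)\prod_{c,j}\Gamma(a_j-t_c)\Gamma(t_c-b_j),\qquad\Delta(t)=\prod_{c\ne d}\frac{\Gamma(t_c-t_d-\hbar)}{\Gamma(t_c-t_d)}.$$
Equivalently, $\Phi(\emptyset)=1$ and
$$\Phi(t\cup u)=\Phi(t)\big/(P_tP_t^-Q_tQ_t^+)(u).\tag{8}$$
For $\varphi\in\mathcal W_k$ and a symmetric polynomial $w$, define
$$\langle\varphi,w\rangle_x=\frac1{k!}\int_{(\mathrm i\mathbb R)^k}e^{-(x+\pi\mathrm i)\Sigma t}\,\Phi\,\varphi\,w\,\frac{dt}{(2\pi\mathrm i)^k}.$$
By Stirling's formula, this converges for $-2\pi<\operatorname{Im}x<0$.

The function $\Phi(t)P_{t\setminus t_1}(t_1)$ is holomorphic for $0\le\operatorname{Re}t_1\le1$. The shift $t_1\mapsto t_1+1$ turns it into $(-1)^n\Phi(t)Q_{t\setminus t_1}(t_1)$. Shifting the contour therefore gives, for every symmetric polynomial $v$,
$$\langle\varphi,\mathsf Qv\rangle_x=e^x\langle\varphi,\mathsf Pv\rangle_x.\tag{9}$$
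For $w\in\mathcal P_k$, equations (7) and (9) give
$$\partial_x\langle\varphi,w\rangle_x=\Big\langle\varphi,\Big(\tau-\tau_0-\frac{\hbar fe}{e^x-1}\Big)w\Big\rangle_x.$$
Set
$$\mathcal I_x(\varphi,w)=e^{\tau_0x}\big\langle\varphi,(1-e^{-x})^{-\hbar h/2}w\big\rangle_x.$$
Then $\mathcal I_x(\varphi,\psi(x))$ is constant for every solution $\psi$ of (4). Denote this constant by $\mathcal I(\varphi,\psi)$.

### 3.3. The limit $x\to+\infty$ and completeness

We claim that
$$\mathcal I(\varphi,\Psi w)=\sum_AN_A\,\varphi(A)\,w(A),\qquad N_\emptyset=1,\quad N_{A\cup u}=\frac{-e^{-\pi\mathrm iu}N_A}{(P'_AP_A^-Q_AQ_A^+)(u)}.\tag{10}$$
The recursion is consistent, because the factor for adding two points in different strings is symmetric in them.

Write
$$\Phi=\Phi^\circ\prod_c\frac1{P(t_c)Q(t_c)}\prod_{c\ne d}\frac{t_c-t_d}{t_c-t_d+\hbar}.$$
The symmetric function $\Phi^\circ/\prod_c Q(t_c)$ is holomorphic when all $\operatorname{Re}t_c\in[0,\frac12]$. By (5), we may replace the remaining factor under the integral by $\prod_d1/P_{\{t_1,\dots,t_{d-1}\}}(t_d)$.

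Take $\operatorname{Im}x=-\pi$. Move $t_1$ to the line $\operatorname{Re}t_1=\frac12$, then move $t_2$ in each residue term, and so on. Since $\hbar<0$, the only poles crossed are the points that can be added to the current configuration. The leftover integrals are $O(e^{-\operatorname{Re}x/2})$.

The coefficient of $e^{-x\Sigma A}\varphi(A)w(A)$ is therefore
$$\frac{(-1)^ke^{-\pi\mathrm i\Sigma A}\,\Phi^\circ(A)\,p_A}{k!\,\prod_{u\in A}Q(u)},\qquad p_\emptyset=1,\quad p_A=\sum_{u\text{ removable}}\frac{p_{A\setminus u}}{P'_{A\setminus u}(u)}.$$
By induction, the term indexed by $u$ contributes $\frac{N_A}k\prod_{t\in A\setminus u}\frac{u-t-\hbar}{u-t}$. These terms sum to $N_A$ by (5). The exponents $\Sigma A$ and $\tau_0$ are $O(\hbar)$, so letting $\operatorname{Re}x\to+\infty$ proves (10).

All $N_A$ are nonzero. Hence **the pairing $\mathcal I$ is perfect**.

Define $\mathsf L:\mathcal W_{k+1}\to\mathcal W_k$ by
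$$(\mathsf L\varphi)(t)=\lim_{u\to+\mathrm i\infty}\frac{\mathsf s(u)\,\varphi(t,u)}{\hat P_t(u)}.$$
Trigonometric Lagrange interpolation gives
$$(\mathsf L\varphi)(A)=\sum_{P_A(u)=0}\frac{e^{-\pi\mathrm iu}\,\varphi(A\cup u)}{(P_A'P_A^+P_A^-)(u)}.$$
Comparing this with (6) and (10), we obtain
$$\mathcal I(\varphi,\Psi\mathcal X_0^-w)=-\Gamma(\hbar)\,\mathcal I(\mathsf L\varphi,\Psi w).\tag{11}$$

### 3.4. The limit $x\to0$

Let $x=-\mathrm i\varepsilon$ with $\varepsilon\downarrow0$. Since $\kappa/2-h/2=fe$ and $\hbar$ is small,
$$\mathcal I(\varphi,\Theta w)=\lim\,\langle\varphi,x^{\hbar fe}w\rangle_x.$$
Take $v\in\mathcal P_k$ of weight $m$ with $ev=0$, and take $\varphi\in\mathcal W_{k+r}$. The operator $fe$ acts on $f^rv$ by $r(m-r+1)$. By (7) and (9),
$$\langle\varphi,f^rv\rangle_x=\hbar^{-r}(e^x-1)^r\langle\varphi,\mathsf P^rv\rangle_x.$$

By (5), $\mathsf P^rv=r!\sum v(t)\prod_cP_t(u_c)$, summed over the splittings of the variables into $k$ variables $t$ and $r$ variables $u$. By (8), $\langle\varphi,\mathsf P^rv\rangle_x$ is then the integral of
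$$e^{-(x+\pi\mathrm i)\Sigma t}\Phi(t)v(t)\cdot\Big[\varphi(t,u)\prod_c\frac{\mathsf s(u_c)}{\hat P_t(u_c)}\Big]\cdot\Delta(u)\cdot\prod_c\frac{e^{-(x+\pi\mathrm i)u_c}}{\mathsf s(u_c)}\frac{P_tP_t^+}{Q_tQ_t^+}(u_c)$$
against $dt\,du/\big(k!\,(2\pi\mathrm i)^{k+r}\big)$.

Substitute $u_c=y_c/x$ with $y_c\in\mathbb R$. For fixed $t$ and distinct $y_c>0$, the factors behave as follows as $\varepsilon\to0$:

- The bracket tends to $q^{-r(r-1)/2}(\mathsf L^r\varphi)(t)$.
- $\Delta(u)\sim\varepsilon^{\hbar r(r-1)}\prod_{c<d}|y_c-y_d|^{-2\hbar}$.
- The $c$-th factor of the last product is asymptotic to $-2\pi\mathrm i\,e^{-y_c}(y_c/x)^{\hbar m}$.

If some $y_c<0$, the integrand is exponentially small.

Dominated convergence applies. Since $ev=0$, the polynomial $v$ has degree at most $n-2$ in each variable. In $\Phi(t\cup u)\prod_cP_t(u_c)$, the factor depending on a pair of variables $\eta,\eta'$ is $O\big((1+|\eta-\eta'|)^{-2\hbar}\big)$. The exponents $-2\hbar$ and $\hbar m$ are small and positive. So by Stirling's formula, $\varepsilon^{\hbar r(m-r+1)}$ times the integrand is bounded by a constant multiple of
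$$\prod_c(1+|t_c|)^{-3/2}\prod_c(1+|y_c|)e^{-|y_c|}.$$

Using $q^{-r(r-1)/2}\varepsilon^{\hbar r(r-1)}=x^{\hbar r(r-1)}$, we get
$$\mathcal I(\varphi,\Theta f^rv)=(-\hbar)^{-r}\,\mathcal I(\mathsf L^r\varphi,\Theta v)\int_{\mathbb R_+^r}\prod_cy_c^{\hbar m}e^{-y_c}\prod_{c<d}|y_c-y_d|^{-2\hbar}\,dy.$$
By the Laguerre form of Selberg's integral [M, Ch. 17], the last integral equals
$$\prod_{l=0}^{r-1}\frac{\Gamma(1+(m-l)\hbar)\,\Gamma(1-(l+1)\hbar)}{\Gamma(1-\hbar)}=\frac{\Gamma(1+\hbar)^r}{\prod_{l=0}^{r-1}\gamma(l+1,m-l)}.$$
Therefore
$$\mathcal I\big(\varphi,\Theta(X^-)^rv\big)=(-\Gamma(\hbar))^r\,\mathcal I(\mathsf L^r\varphi,\Theta v).\tag{12}$$

### 3.5. Proof of Proposition 3

Since $\mathcal I$ is perfect, (11) and (12) give $(C\mathcal X_0^-C^{-1})^rv=(X^-)^rv$. The vectors $(X^-)^rv$ span the model. So $C\mathcal X_0^-=X^-C$ on each of its weight spaces, for all small $\hbar<0$.

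It follows that every coefficient of $C\mathcal X_0^--X^-C\in Y[[\hbar]]$ annihilates the model. The matrix elements are polynomial in $b^\circ$, so this remains true for $b_j^\circ=a_j^\circ-1$.

At those values, the functions supported on configurations with all $m_j\le1$ form a submodule of dimension $2^n$. It has the same highest weight as the simple module $\bigotimes_j\mathbb C^2(a_j^\circ)$, and hence is isomorphic to it. By Lemma 1, the coefficients annihilate every finite-dimensional module. This proves the statement for $X^-$.

In a finite-dimensional $U_q(\mathfrak{sl}_2)$-module with $q$ not a root of unity, $E$ is determined by $F$ and the weights. Indeed, the highest weight vectors of weight $m$ form the kernel of $F^{m+1}$ in that weight. The statement for $X^+$ now follows from §2.2, Lemma 2 and continuity. ∎

## 4. Arbitrary rank, small $\hbar$

Identify $\mathrm{Sol}_\hbar(V)$ with $V$ using $\Psi$. For $i\in I$ put
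$$E_i=q_i^{1/2}\mathcal X^+_{i,0},\qquad F_i=q_i^{-1/2}\mathcal X^-_{i,0}.$$
The elements $d_i^{-1}\xi_{i,r}$ and $d_i^{-1/2}x^\pm_{i,r}$ satisfy the relations of $Y_{d_i\hbar}(\mathfrak{sl}_2)$. Let $X_i^\pm$ and $C_i$ be the corresponding operators of §3.

### 4.1. The finite nodes

**Proposition 4.** For $i\in I$ and small $\hbar$,
$$\Psi\,\mathcal X^\pm_{i,0}\,\Psi^{-1}=\Theta\,X_i^\pm\,\Theta^{-1},\tag{13}$$
and $S_i=\mathbb T_i$.

*Proof.* Write $\Psi=\Theta\,C(y)$. The tangential part of $\omega$ on the wall $\zeta=0$ is
$$\omega'=-T(dy)+\frac12\sum_{\beta>0,\ \beta\ne\alpha_i}\frac{d\beta}{e^{\beta(y)}-1}\,\kappa_\beta.$$
It commutes with $e_i$ and $f_i$. For the first term, this is (1). For the second, the roots in one $\alpha_i$-string agree on the wall, and the sum of $\kappa_\beta$ over a string is $\mathfrak{sl}_2$-invariant.

We have
$$dC\,C^{-1}=\zeta^{-\hbar\kappa_i/2}\big(\hbar\omega'+O(\zeta)\big)\zeta^{\hbar\kappa_i/2}.$$
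Letting $\zeta\to0$ gives $dC=\hbar\omega'C$. Hence $C(y)^{-1}X_i^\pm C(y)$ is independent of $y$.

To compute it, take $y=R\lambda$ with $\lambda=\sum_{j\ne i}\omega_j^\vee$, and let $R\to+\infty$. Then
$$C(y)=\big(C_i+O(e^{-R})\big)e^{-R\hbar T(\lambda)}.$$
By (1), $T(\lambda)$ commutes with $\mathcal X^\pm_{i,0}$, which equals $C_i^{-1}X_i^\pm C_i$ by Proposition 3. Conjugation by $e^{R\hbar T(\lambda)}$ has norm $O(e^{R/2})$ for small $\hbar$. So the constant is $\mathcal X^\pm_{i,0}$, which proves (13).

By equivariance and uniqueness in (2), $\tilde s_iH_y(-\zeta)\tilde s_i^{-1}=H_y(\zeta)$. Continuing from $\operatorname{Im}\zeta<0$ through $\operatorname{Re}\zeta>0$ gives $-\zeta=e^{\pi\mathrm i}\zeta$. So the matrix of $S_i$ in the frame $\Theta$ is $\tilde s_iq^{\kappa_i/2}$. By (13) and Lemma 2, this is also the matrix of $\mathbb T_i$. ∎

### 4.2. The affine node

Let the extended affine Weyl group act on $\mathfrak h$, with a coweight $\lambda$ acting by $t_\lambda x=x+\delta\lambda$. Its braid group is generated by the elements attached to $s_i$ and $t_{\omega_i^\vee}$, $i\in I$. It acts on $U_q(L\mathfrak g)$ by Lusztig's automorphisms $\mathbf T_w$.

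We use Beck's theorem ([B, Lemma 3.2 and Theorem 4.7], see also [Da]). It identifies the Drinfeld and Drinfeld–Jimbo presentations, with the following properties:

- The Drinfeld generators of mode $0$ are $E_i$ and $F_i$, $i\in I$.
- $\mathbf T_{t_{\omega_j^\vee}}$ sends the generator with indices $(\pm,i,k)$ to the one with indices $(\pm,i,k\mp\delta_{ij})$, up to a sign depending only on $i$ and $j$.
- If $w\alpha_i=\alpha_j$ with $i,j\in\hat I$, then $\mathbf T_wE_i=E_j$ and $\mathbf T_wF_i=F_j$.

Take $\hbar$ small with $q$ transcendental. The operators $q_i^{\pm1/2}\mathcal X^\pm_{i,k}$ then define a representation $\pi$ of $U_q(L\mathfrak g)$.

For $w$ in the extended affine Weyl group, choose a lift $\dot w\in G$ of its linear part, and set
$$(S_w\psi)(x)=\dot w\,\psi(w^{-1}x).$$
Here $\psi$ is continued within the convex region where $\operatorname{Re}a>0$ for the positive affine roots $a$ with $wa<0$, and $\operatorname{Im}a<0$ for the other positive affine roots. When lengths add, inversion sets concatenate. So $S_wS_{w'}=S_{ww'}$ in that case, with the product lift. Each $S_w^{\pm1}$ is entire in $\hbar$.

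For dominant $\lambda$, the continuation can be done inside the tube where $\Psi$ is defined. With the trivial lift, this gives $S_{t_\lambda}=e^{-2\pi\mathrm i\hbar T(\lambda)}$. By (1) and (3), this operator conjugates $\mathcal X^\pm_{i,k}$ to $\mathcal X^\pm_{i,k\mp\alpha_i(\lambda)}$. Also, for $i\in I$, the operator $S_i=\mathbb T_i$ implements $\mathbf T_{s_i}$ up to signs [L, §37.1].

Consequently, for every $w$ there is a character $\chi$ of the root lattice, independent of $\hbar$ and $V$, such that
$$S_w\,\pi(X)\,S_w^{-1}=\chi(\beta)\,\pi(\mathbf T_wX)\qquad\text{for $X$ of weight }\beta.\tag{14}$$

Choose a long simple root $\alpha_j$ and an element $w$ with $w\alpha_j=\alpha_0$. Choose $\dot w$ to carry $(e_j,f_j)$ to $(e_0,f_0)$, and define
$$E_0=S_wE_jS_w^{-1},\qquad F_0=S_wF_jS_w^{-1}.\tag{15}$$
By (14), these are the images under $\pi$ of the affine Chevalley generators, rescaled by mutually inverse constants. So all the Drinfeld–Jimbo relations hold.

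Finally, $ws_j=s_0w$, and lengths add on both sides. Therefore
$$S_0=S_wS_jS_w^{-1}=S_w\mathbb T_jS_w^{-1}=\mathbb T_0.$$
By continuity, the relations and the equalities $S_i=\mathbb T_i$ hold for all small $\hbar$.

## 5. All values of $\hbar$

From now on, operators on $\mathrm{Sol}_\hbar(V)$ are viewed through evaluation at a point.

**Proposition 5.** For $i\in I$ and $r\ge1$, the operator $F_i^{(r)}$ extends to an entire function of $\hbar$.

This implies Theorem A. The other divided powers are entire by (15) and the relation $S_iF_iS_i^{-1}=-K_i^{-1}E_i$. The relations of Lusztig's form, naturality and the equalities $S_i=\mathbb T_i$ then persist by analytic continuation.

To prove the proposition, fix $\hbar_0\ne0$. "Generic" will mean outside a countable union of hyperplanes.

### 5.1. Reduction to generic tensor products

The operator $X_i^-$ commutes with the Casimir element of the $i$-th $\mathfrak{sl}_2$. So by (13), on each weight space $F_i^{(r)}$ equals
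$$Z(\zeta,\hbar)=H_y(\zeta)\,\frac{(X_i^-)^r}{[r]_{q_i}!}\,H_y(\zeta)^{-1}$$
times a scalar that is entire and nowhere zero in $\hbar$.

For bounded $\hbar$, only finitely many of the operators $k-\frac\hbar2\operatorname{ad}\kappa_i$ in (2) can be singular. After multiplication by a polynomial in $\hbar$, the Frobenius series for $H_y^{\pm1}$ converge locally uniformly. Thus $Z$ is meromorphic in $\hbar\in\mathbb C$. It is regular at $\hbar_0$ exactly when the coefficient of $\zeta^k(\hbar-\hbar_0)^{-p}$ vanishes for all $k\ge0$ and $p\ge1$.

By (2), each such coefficient is built from elements of $Y$ and spectral projections of $\kappa_i$ and $h_i$. On any vector of a $\mathfrak g$-locally finite module, only finitely many terms contribute. So the coefficient is a natural operator.

By Lemma 1, it is enough to prove regularity at $\hbar_0$ on $U(s_1)\otimes\dots\otimes U(s_p)$, for one $G$-faithful module $U$, all $p$ and generic $s$.

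### 5.2. The case $\mathfrak{sl}_2$

Take $U=\mathbb C^2$, and realize the tensor product as in §3.5, on subsets $A\subset\{a_1,\dots,a_n\}$. For generic $a^\circ$, no two eigenvalues of $\tau$ differ by a nonzero integer at $\hbar_0$. So $\Psi^{\pm1}$ is regular there.

With $b_j=a_j-\hbar$ and $u=a_l$, the matrix element (6) becomes
$$\prod_{j\ne l}\frac{\Gamma(1+u-a_j)}{\Gamma(u-a_j+\hbar)}\ \prod_{t\in A}\nu(u-t)\,\frac{\mathsf s(u-t-\hbar)}{\mathsf s(u-t)},\qquad\nu(z)=\frac{\Gamma(1+z+\hbar)\Gamma(1-z+\hbar)}{\Gamma(1+z)\Gamma(1-z)}.$$
For generic $a^\circ$, every factor is regular at $\hbar_0$.

A matrix element of $(\mathcal X_0^-)^r$ is a sum over the orders in which points $u_1,\dots,u_r$ are added. Since $\nu$ is even, it is a regular factor times the Hall–Littlewood sum
$$\sum_{\sigma\in S_r}\prod_{c<d}\frac{\mathsf s(u_{\sigma d}-u_{\sigma c}-\hbar)}{\mathsf s(u_{\sigma d}-u_{\sigma c})}=[r]!.$$
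Hence $F^{(r)}$ is regular at $\hbar_0$.

### 5.3. Induction on the rank

Let $\mathfrak g$ have rank at least $2$. For a node $j$, put $\lambda=\omega_j^\vee$. Call $j$ *good* if there is a $G$-faithful finite-dimensional $Y$-module $U=\bigoplus U'$ such that, in each summand $U'$, the operator $T(\lambda)$ has a single eigenvalue on each eigenspace of $\lambda$.

Suppose $j$ is good and $i\ne j$. The coproduct of $T(\lambda)$ is $T(\lambda)\otimes1+1\otimes T(\lambda)$ plus a strictly triangular term. The shift by $s$ adds $s\lambda$ to $T(\lambda)$. So the eigenvalues of $T(\lambda)$ on $U'_1(s_1)\otimes\dots\otimes U'_p(s_p)$ have the form
$$\sum_k\big(s_kn_k+c_k(n_k)\big),$$
where $n_k$ runs over the eigenvalues of $\lambda$ on $U_k'$. For generic $s$, no two eigenvalues of $\hbar_0T(\lambda)$ differ by a nonzero integer.

Factor $\Psi=H'\,\Psi_0$, where $\Psi_0=H|_{z_j=0}\,e^{-\hbar T(x)}$. As a power series in $z_j$, the factor $H'$ is determined by a Frobenius recursion with operators $k-\hbar\operatorname{ad}T(\lambda)$, $k\geq1$. Hence $H'$ is regular and invertible at $\hbar_0$.

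The factor $\Psi_0$ is a product of an exponential of $T(\lambda)$ and the canonical solutions for the components of $I\setminus\{j\}$. All of these commute with $\mathcal X^-_{i,0}$, except the one for the component containing $i$. By induction on the rank, $\Psi_0(\mathcal X^-_{i,0})^r\Psi_0^{-1}/[r]_{q_i}!$ is entire. So $F_i^{(r)}$ is regular at $\hbar_0$ on these tensor products, and by §5.1 on every $V$.

Simple roots of equal length are conjugate under the Weyl group. By (14), it is therefore enough to treat one node $i$ of each length. It remains to find, for each length, a good node $j$ such that $I\setminus\{j\}$ contains a node of that length.

### 5.4. Good nodes

The $\mathfrak g$-modules in the table extend to $Y$-modules, and so does $\mathfrak g\oplus\mathbb C$ [D, Theorems 7 and 8].

| $\mathfrak g$ | summands $U'$ | type of $I\setminus\{j\}$ | dimensions of the $\lambda$-eigenspaces |
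|---|---|---|---|
| $A_n$ | vector | $A_{n-1}$ | $1,n$ |
| $B_n$, $n\ge3$ | spin | $B_{n-1}$ | $2^{n-1},2^{n-1}$ |
| $C_n$, $n\ge3$ | vector | $C_{n-1}$ | $1,2n-2,1$ |
| $C_2$ | vector | either $A_1$ | $1,2,1$ or $2,2$ |
| $D_n$ | both half-spin | $D_{n-1}$ | $2^{n-2},2^{n-2}$ |
| $E_6$ | $27$ | $D_5$ | $1,16,10$ |
| $E_7$ | $56$ | $E_6$ | $1,27,27,1$ |
| $F_4$ | $26$ | $C_3$ | $6,14,6$ |
| $G_2$ | $7$ | either $A_1$ | $2,3,2$ or $1,2,1,2,1$ |

Each listed eigenspace is irreducible under the Levi subalgebra $\mathfrak l$ of $I\setminus\{j\}$. By (1), $T(\lambda)$ commutes with $\mathfrak l$. Schur's lemma shows that these nodes are good.

For $E_8$, take $U=\mathfrak g\oplus\mathbb C\mathbf 1$ and let $j$ be the trivalent node. Then $[\mathfrak l,\mathfrak l]=\mathfrak{sl}_2\oplus\mathfrak{sl}_3\oplus\mathfrak{sl}_5$. The positive eigenspaces of $\lambda$ are
$$\mathfrak g_c=\bigotimes_{p=2,3,5}\wedge^{c\bmod p}\,\mathbb C^p\qquad(c=1,\dots,6),$$
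of dimensions $30,30,20,15,6,5$. These and their duals are irreducible under $\mathfrak l$. The zero eigenspace is generated over $\mathfrak l$ by $\mathfrak h\oplus\mathbb C\mathbf 1$. So we must show that $T(\lambda)$ has a single eigenvalue on this 9-dimensional space.

The map $J(h)=T(h)+\frac14\sum_{\alpha>0}\alpha(h)\kappa_\alpha$ extends to Drinfeld's equivariant map $J:\mathfrak g\to Y$. In type $E_8$, the bracket is the only equivariant map $\mathfrak g\otimes\mathfrak g\to\mathfrak g$ up to a scalar. So there is a constant $c_0$ such that, for $h,v\in\mathfrak h$,
$$T(h)v=c_0\,(h,v)\,\mathbf 1-\frac12\sum_{\alpha>0}\alpha(h)\alpha(v)\,\alpha,\qquad T(h)\mathbf 1\in\mathfrak h.$$

For $k\ne j$, the sums $\sum_{\alpha(\lambda)=c}(\alpha,\alpha_k)^2$ for $c=1,\dots,6$ are
$$(30,0,20,0,6,0),\qquad(20,20,0,10,4,0),\qquad(12,18,12,6,0,2),$$
according as $\alpha_k$ belongs to $\mathfrak{sl}_2$, $\mathfrak{sl}_3$ or $\mathfrak{sl}_5$. In all three cases,
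$$\sum_{\alpha>0}\alpha(\lambda)(\alpha,\alpha_k)^2=120.$$
Since $T(\lambda)$ commutes with $\tilde s_k$, it follows that $T(\lambda)\alpha_k=-30\,\alpha_k$.

The $(-30)$-eigenspace thus contains the 7-dimensional space $\lambda^\perp$. It also contains $T(\alpha_k)\alpha_k$, whose $\mathfrak h$-component has inner product $-60$ with $\lambda$. So its dimension is at least $8$. The trace of $T(\lambda)$ on $\mathfrak h\oplus\mathbb C\mathbf 1$ is
$$-\sum_cc\,\dim\mathfrak g_c=-270=9\cdot(-30).$$
Hence all nine eigenvalues equal $-30$, and $j$ is good.

This completes the proofs of Proposition 5 and Theorem A. ∎

## 6. Proofs of the corollaries

**Corollary B.** As a $\mathfrak g$-module, the given module is $V_0[[\hbar]]$ for some finite-dimensional $V_0$. For numerical $\hbar\neq0$, a $Y_\hbar$-structure on $V_0$ is determined by the map $\hbar T:\mathfrak h\to\operatorname{End}V_0$, subject to polynomial equations. Let $\mathcal R$ be the Zariski closure of the set of these pairs $(\hbar,\hbar T)$. The given module is a $\mathbb C[[\hbar]]$-point of $\mathcal R$.

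The recursion (2) is nonsingular when $|\hbar|$ is below a bound that depends only on $V_0$. On that part of $\mathcal R$, the right side of (13), together with (15), defines $E_i$ and $F_i$ holomorphically.

Where $\hbar\ne0$, these are the operators of Theorem A. So the quantum relations and the equalities $S_i=\mathbb T_i$ hold there. By density they hold at $\hbar=0$ too. They are thus identities of holomorphic functions on the reduced variety $\mathcal R$, and hold at the formal point. ∎

**Corollary C.** Normalize $e_0$ so that (15) involves no rescaling. Let $L$ be a simple module. By the equivalence of categories in [GTL2], there is a simple $Y_\hbar$-module $V$ with $\dim V=\dim L$ whose Drinfeld roots exponentiate to those of $L$.

Keep the underlying $Y$-module fixed and vary $\hbar$. The commuting loop generators act on the top weight line of $\mathrm{Sol}_\hbar(V)$ by entire functions of $\hbar$. For small $\hbar$, Theorem A(3) and [GTL2] show that these functions are given by the exponentiated Drinfeld roots. The same then holds for all $\hbar$.

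So $L$ is a subquotient of $\mathrm{Sol}_\hbar(V)$. The dimensions agree, so the two modules are isomorphic. ∎

## References

- [ATL] A. Appel, V. Toledano Laredo, *Monodromy of the Casimir connection of a symmetrisable Kac–Moody algebra*, arXiv:1512.03041.
- [B] J. Beck, *Braid group action and quantum affine algebras*, Comm. Math. Phys. 165 (1994).
- [Ch] I. Cherednik, *Double Affine Hecke Algebras*, Cambridge, 2005, Ch. 1.
- [CP] V. Chari, A. Pressley, *A Guide to Quantum Groups*, Cambridge, 1994.
- [D] V. Drinfeld, *Hopf algebras and the quantum Yang–Baxter equation*, Soviet Math. Dokl. 32 (1985).
- [Da] I. Damiani, *From the Drinfeld realization to the Drinfeld–Jimbo presentation of affine quantum algebras: injectivity*, Publ. RIMS 51 (2015).
- [EV] P. Etingof, A. Varchenko, *Periodic and quasi-motivic pencils of flat connections*, arXiv:2401.00636.
- [GTL1] S. Gautam, V. Toledano Laredo, *Monodromy of the trigonometric Casimir connection for $\mathfrak{sl}_2$*, arXiv:1109.2367.
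- [GTL2] S. Gautam, V. Toledano Laredo, *Yangians, quantum loop algebras and abelian difference equations*, J. Amer. Math. Soc. 29 (2016), arXiv:1310.7318.
- [L] G. Lusztig, *Introduction to Quantum Groups*, Birkhäuser, 1993.
- [M] M. L. Mehta, *Random Matrices*, 3rd ed., Elsevier, 2004.
- [O] A. Okounkov, *On the crossroads of enumerative geometry and geometric representation theory*, arXiv:1801.09818.
- [S] A. Smirnov, *Quantum differential and difference equations for $\mathrm{Hilb}^n(\mathbb C^2)$*, arXiv:2102.10726.
- [T] V. Tarasov, *Completeness of the hypergeometric solutions of the qKZ equation at level zero*, preprint MPI 98-87 (1998).
- [TL1] V. Toledano Laredo, *The trigonometric Casimir connection of a simple Lie algebra*, J. Algebra 329 (2011), arXiv:1003.2017.
- [TL2] V. Toledano Laredo, *Quasi-Coxeter quasitriangular quasibialgebras and the Casimir connection*, arXiv:1601.04076.
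- [TV1] V. Tarasov, A. Varchenko, *Geometry of $q$-hypergeometric functions as a bridge between Yangians and quantum affine algebras*, Invent. Math. 128 (1997).
- [TV2] V. Tarasov, A. Varchenko, *Dynamical differential equations compatible with rational qKZ equations*, Lett. Math. Phys. 71 (2005).
- [X] X. Xu, *Representations of quantum groups arising from the Stokes phenomenon*, preprint (2020).
- [Z1] T. Zhu, *From quantum difference equation to Dubrovin connection of affine type A quiver varieties*, arXiv:2405.02473.
- [Z2] T. Zhu, *Quantum dynamical Weyl groups from quantum loop groups of arbitrary shuffle type*, arXiv:2606.14262.
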